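\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calj}{\mathcal{J}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\del}{\partial}
\newcommand{\cs}{\mathbin{\#}}

\title[Torsion and the transfinite term of the bipolar filtration]{Torsion and the Transfinite Term of the Bipolar Filtration of Topologically Slice Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\calt_0\supset\calt_1\supset\cdots$ be the bipolar filtration of the smooth concordance group of topologically slice knots. We show that $\calt_\omega=\bigcap_n\calt_n$ is nonzero, which answers a question of Cha and Kim. In fact it contains $\Z^\infty\oplus\Z_2^\infty$, even modulo Alexander polynomial one knots. We also show that $\calt_n/\calt_{n+1}$ contains $\Z_2^\infty$ for every $n\geq1$, again modulo these knots, which proves a conjecture of Chen. The elements of $\calt_\omega$ are detected by applying the $10/8$ theorem to cyclic covers.
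\end{abstract}

\maketitle

\section{Introduction}

A knot in $S^3$ can bound a locally flat disk in $B^4$ without bounding a smooth one. This difference between the two categories is recorded by the subgroup $\calt$ of the smooth concordance group that consists of topologically slice knots. By Freedman's theorem \cite{FQ}, $\calt$ contains the subgroup $\Delta$ of classes of knots with Alexander polynomial one.

Cochran, Harvey and Horn \cite{CHH} filtered $\calt$ using slice disks in definite $4$-manifolds. A knot is \emph{$n$-positive} if it bounds a smooth disk $\cald$ in a compact smooth $4$-manifold $V$, with $\del V=S^3$, such that
\begin{itemize}
\item $V$ is simply connected and positive definite, and
\item $H_2(V)$ has a basis of disjoint embedded surfaces $S_i\subset V-\cald$ whose fundamental groups map into the $n$th derived subgroup of $\pi_1(V-\cald)$.
\end{itemize}
If $V$ is instead negative definite, the knot is \emph{$n$-negative} and $V$ is an \emph{$n$-negaton}. The knots with both properties form the group $\calb_n$ of \emph{$n$-bipolar} knots. The \emph{bipolar filtration} is given by $\calt_n=\calb_n\cap\calt$. We put $\calt_\omega=\bigcap_n\calt_n$ and $\calt_{\omega+1}=0$.

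Cochran and Horn \cite{CH} proved that $\calt_0/\calt_1$ has infinite rank, even modulo $\Delta$. The same is now known for every $\calt_n/\calt_{n+1}$, by Cha--Kim \cite{CK} and Cha \cite{Cha} for $n\geq2$ and by Kim--Kim--Kim \cite{KKK} for $n=1$. Torsion was known only for $n=0$. There Chen \cite{Chen} found $\Z_2^\infty$ among the knots of \cite{HKL}, and he conjectured that it occurs for all $n$. It was also unknown whether $\calt_\omega$ is nonzero; this is question (ii) in the introduction of \cite{CK}. Our main result settles both problems.

\begin{thm}\label{thm:main}
For every $n\in\{0,1,2,\dots,\omega\}$, the group $\calt_n/\langle\calt_{n+1},\Delta\cap\calt_n\rangle$ contains $\Z^\infty\oplus\Z_2^\infty$.
\end{thm}

For finite $n$ the subgroup $\Z^\infty$ comes from the papers just cited. For $n=0$ the subgroup $\Z_2^\infty$ is Chen's. His argument uses only the $d$-invariants of double branched covers, so it is unaffected by adding a knot in $\calt_0$ with Alexander polynomial one, whose cover is a homology sphere with $d=0$ \cite[Proposition 1.2]{CHH}. The remaining cases are new.

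\begin{thm}\label{thm:omega}
The group $\calt_\omega/(\Delta\cap\calt_\omega)$ contains $\Z^\infty\oplus\Z_2^\infty$, and $\Delta\cap\calt_\omega$ contains $\Z^\infty$.
\end{thm}

\begin{thm}\label{thm:finite}
For each integer $n\geq1$ there are negative amphichiral knots $K_1,K_2,\dots$ in $\calt_n$ that generate a copy of $\Z_2^\infty$ in $\calt_n/\langle\calt_{n+1},\Delta\cap\calt_n\rangle$.
\end{thm}

The invariants that have been used to study the filtration vanish on $\calt_\omega$, so Theorem~\ref{thm:omega} needs a different obstruction. We use Furuta's $10/8$ theorem, which Donald and Vafaee \cite{DV} applied to spin fillings of zero surgeries. The main step is to construct knots in $\Delta\cap\calt_\omega$ whose zero surgeries bound $4$-manifolds of bounded size containing characteristic spheres of arbitrarily large square. The construction uses surgery descriptions over $\Z[t^{\pm1}]$, as in \cite{FHMT}, and a single clasper move \cite{Hab}. We then pass to cyclic covers of large degree. This device goes back to Casson and Gordon \cite{CG} and was recently combined with real Seiberg--Witten theory in \cite{KPT}.

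For Theorem~\ref{thm:finite} we follow \cite{CHH,CK} in treating some slice disks with $d$-invariants and the rest with topological invariants, and we use a $d$-invariant calculation from \cite{CK}. Our knots are made by symmetric infection, as in \cite{Liv,CHL2,HKL}. The new point is to infect $X\cs-X$ along curves that run through both summands. We do not obtain direct summands in any of these theorems.

\subsection*{Conventions}
Manifolds are smooth and oriented. We write $\Lambda=\Z[t^{\pm1}]$. For a knot $K$, let $M_K$ be the zero surgery, $A(K)=H_1(M_K;\Lambda)$ the Alexander module, and $\Sigma_q(K)$ the $q$-fold branched cover. \emph{Infection} along a framed curve $\eta$ by a knot $J$ replaces a neighborhood of $\eta$ by the exterior of $J$, with the meridian of $J$ glued to the longitude of $\eta$. Infection curves in $S^3$ always form a $0$-framed unlink, and the result of infecting a knot $R$ is written $R(\eta,J)$. Infection by a topologically slice knot preserves the topological concordance class. Infection along a null-homologous curve preserves the Alexander module. By \cite[Proposition 3.3]{CHH},
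\begin{equation}\label{eq:infect}
R\in\calb_n,\quad \eta\in\pi_1(S^3-R)^{(j)},\quad J\in\calb_{n-j}\quad\Longrightarrow\quad R(\eta,J)\in\calb_n,
\end{equation}
and the same holds for positive and for negative knots.

\section{$J_k$ lies in $\calt_\omega$}\label{sec:Jk}

In this section we construct knots $J_k\in\Delta\cap\calt_\omega$. Let $U$ be an unknot. Disjoint curves $x,y\subset S^3-U$ that have linking number zero with $U$ lift to the universal cover $\mathbb R^3$. After choosing lifts, put
\[ \lk_t(x,y)=\sum_j\lk(\tilde x,t^j\tilde y)\,t^j\in\Lambda . \]
For framed $x$, define $\lk_t(x,x)$ using a push-off. If $c$ bounds a disk missing $U$, then a full twist along this disk changes $\lk_t(x,y)$ by $\pm\lk_t(x,c)\lk_t(c,y)$.

\begin{lem}\label{lem:criterion}
Let $c_1\cup\dots\cup c_r\subset S^3-U$ be a framed link with $\lk(c_i,U)=0$ and $\lk_t(c_i,c_j)=\varepsilon\delta_{ij}$, where $\varepsilon=\pm1$. Suppose that surgery on this link gives $S^3$, and let $J$ be the image of $U$. Then $J$ has Alexander polynomial one. It is $n$-positive for all $n$ if $\varepsilon=1$, and $n$-negative for all $n$ if $\varepsilon=-1$.
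\end{lem}

\begin{proof}
The matrix $\varepsilon I$ presents $A(J)$, which is therefore zero. Attach $2$-handles to $B^4$ along the link to get $V$, and let $\cald\subset B^4$ be the standard disk for $U$. Then $V$ is simply connected with form $\varepsilon I$, and $\pi_1(V-\cald)=\Z$. The handles give immersed spheres in $V-\cald$ with equivariant intersection matrix $\varepsilon I$.

Resolve each self-intersection whose double point loop is trivial by inserting an annulus. The other intersections and self-intersections occur in pairs with null-homotopic Whitney circles. Remove each pair by tubing one sheet along an arc in the other. These operations create only null-homotopic loops. We obtain a basis of disjoint embedded surfaces whose fundamental groups map trivially to $\pi_1(V-\cald)$.
\end{proof}

Let $w$ be a $3$-braid whose first strand returns to the first position. Form a link $\widehat w$ by capping the second and third strands together at the top and at the bottom, and joining the ends of the first strand by an arc on the left. Put
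\[ w_k=\sigma_1^{2k}\sigma_2^{-1}\sigma_1^{2k},\qquad L_k=\widehat{w_k}=U\cup\gamma, \]
where $U$ contains the first strand. Both components are unknotted, and $L_0$ is the unlink. The two strands of $\gamma$ are oppositely oriented and $\sigma_2^{-1}$ exchanges them, so $\lk(U,\gamma)=0$.

\begin{lem}\label{lem:Lk}
There are a sign $\varepsilon$ and curves $c_1,\dots,c_k$, bounding disjoint disks that miss $U$, such that $\lk(c_i,\gamma)=0$ and $\varepsilon$-framed surgery on $c=\bigcup c_i$ turns $L_k$ into the unlink.
\end{lem}

\begin{proof}
The full twist $z=(\sigma_1^2\sigma_2)^2=\sigma_2^2\cdot\sigma_1\sigma_2^2\sigma_1$ is central. Both factors in the last expression can be undone next to a cap, so $\widehat{zw}=\widehat w$. Changing the crossing $\sigma_2^{-1}$ in $w_k$ gives
\[ \sigma_1^{2k-2}(\sigma_1^2\sigma_2\sigma_1^2)\sigma_1^{2k-2}=z\,w_{k-1}. \]
Thus $L_k$ becomes $L_{k-1}$ after one self-crossing of $\gamma$ is changed, and the sign of that crossing does not depend on $k$. The $k$ changes leading to $L_0$ are specified by framed arcs, which can be taken disjoint from each other and from $U$. Let the $c_i$ be the corresponding crossing circles.
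\end{proof}

Let $S_c$ be the result of this surgery. We now modify $\gamma$ so that its lifts do not link those of $c$. Take a small standard punctured torus $F$ near $U$, with dual curves $x,y$ bounding compressing disks $G_x,G_y$. Arrange that $G_x$ meets $U$ once, and that otherwise $F\cup G_x\cup G_y$ misses $U\cup\gamma\cup c$. Join $\del F$ to $\gamma$ by a band $b$ whose interior misses all of these.

By an ambient isotopy of $S_c$ that fixes $U\cup\gamma\cup b\cup G_x$, push fingers of the band of $F$ with core $y$ across the surgery solid tori. Afterwards $F$ again lies in $S^3-(U\cup\gamma\cup c)$, but $y$ has been band summed with framed push-offs of the $c_i$. A finger may have either sign and may wind around $U$ any number of times. Hence the polynomials $\lk_t(y,c_i)$ can be prescribed arbitrarily.

Let $\gamma'$ be the band sum of $\gamma$ and $\del F$ along $b$. The curve $\del F$ is the commutator of $x$ and $y$, and $x$ links $U$ once. Therefore
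\[ \lk_t(\gamma',c_i)=\lk_t(\gamma,c_i)\pm t^j(1-t)\lk_t(y,c_i), \]
where the unit $\pm t^j$ does not depend on the fingers. As $\lk(\gamma,c_i)=0$, the first term is divisible by $1-t$. We can therefore choose the fingers so that the first of the following holds.
\begin{enumerate}
\item[(a)] $\lk_t(\gamma',c_i)=0$ for all $i$.
\item[(b)] $\gamma'$ is unknotted in $S^3$.
\item[(c)] $U\cup\gamma'$ is an unlink in $S_c$.
\end{enumerate}
For (b), compress $F$ along $G_x$ to see that $\gamma'$ is isotopic to $\gamma$ in $S^3$. For (c), compress along $G_y$ to see that they are isotopic in $S_c-U$.

By (b), surgery on $\gamma'$ with framing $\varepsilon$ gives $S^3$. Define $J_k$ to be the image of $U$.

\begin{prop}\label{prop:Jk}
The knot $J_k$ has Alexander polynomial one and lies in $\calt_\omega$.
\end{prop}

\begin{proof}
Identify $S_c$ with $S^3$ by twisting along the disks bounded by $c$. This fixes $U$ and carries $\gamma'$ to a curve $\gamma''$, which by (c) bounds a disk missing $U$. By (a), the twists do not change $\lk_t(\gamma',\gamma')$. Hence $\lk_t(\gamma',\gamma')=\varepsilon$, and Lemma~\ref{lem:criterion} applies to $\gamma'$ with sign $\varepsilon$.

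The twists are undone by $(-\varepsilon)$-framed surgery on $c$. So $J_k$ is also obtained from $U$ by surgery on $\gamma''\cup c$, with framing $\varepsilon$ on $\gamma''$ and $-\varepsilon$ on each $c_i$. Here $\lk_t(c_i,c_j)=-\varepsilon\delta_{ij}$ and $\lk_t(\gamma'',c_i)=0$. Blowing down $\gamma''$ therefore changes neither $U$ nor $\lk_t(c_i,c_j)$. Lemma~\ref{lem:criterion} now applies with sign $-\varepsilon$.
\end{proof}

\section{Characteristic spheres}\label{sec:spheres}

In this section we set up the obstruction and evaluate it on $J_k$. A \emph{marked} $4$-manifold is a compact $4$-manifold $W$ with a spin structure $\sss$ on $\del W$ and a disjoint union $S$ of embedded spheres dual to the relative class $w_2(W,\sss)$. Put $m(W)=S\cdot S$. A spin manifold is marked with $S=\emptyset$.

The \emph{size} $|W|$ of a space is its total rational Betti number. Gluing marked manifolds along boundary components with matching spin structures gives a marked manifold. Since $|\del W|\leq2|W|$, the Mayer--Vietoris sequence shows that gluing any collection at once at most doubles the total size.

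\begin{prop}\label{prop:furuta}
If marked manifolds $W_1,\dots,W_r$ glue to a closed marked manifold, then $\bigl|\sum m(W_i)\bigr|\leq18\sum|W_i|$.
\end{prop}

\begin{proof}
It suffices to show that $|m(X)|\leq9b_2(X)$ for closed connected $X$. We may assume $m=m(X)>0$. Tube the spheres together, and blow up $m-1$ times to get a characteristic sphere of square one. Blowing it down gives a spin manifold $X'$ with $\sigma(X')=\sigma(X)-m$ and $b^+(X')=b^+(X)-1$. Every closed spin $4$-manifold satisfies $|\sigma|\leq8b^+$, by Furuta \cite{Fur} in the indefinite case and Donaldson \cite{Don} in the definite case. Thus $m\leq\sigma(X)+8b^+(X)$.
\end{proof}

Call a framed curve in a spin $3$-manifold \emph{even} if the spin structure extends over a $2$-handle attached along it, and \emph{odd} otherwise. In $S^3$ this is the parity of the framing. The two spin structures on $M_J$ are called even and odd according to the type of the $0$-framed meridian. The even one extends over the trace of the surgery.

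\begin{prop}\label{prop:filling}
There is a constant $c_0$ such that, for every even $k$, the odd spin structure on $M_{J_k}$ bounds a marked manifold of size at most $c_0$ with $m=\varepsilon-4k$.
\end{prop}

\begin{proof}
Let $M^0$ be surgery on $L_k=U\cup\gamma$ with framings $(0,\varepsilon)$. The link $L_k$ comes from $L_0$ by $k$ right-handed twists along each of two circles $a_1,a_2$, and each $a_i$ links both $U$ and $\gamma$ once. So $M^0$ bounds the $2$-handlebody $W^0$ on the following link: the unlink $L_0$ with framings $(-2k,\varepsilon-2k)$, the $a_i$ with framing $0$, and a $k$-framed meridian of each $a_i$. As $k$ is even, the sublink $L_0$ is characteristic. It determines a spin structure on $M^0$ for which the meridian of $U$ is odd \cite[Section 5.7]{GS}, and it gives two disjoint spheres that mark $W^0$. We have $|W^0|=7$ and $m(W^0)=\varepsilon-4k$.

The manifold $M_{J_k}$ is surgery on $U\cup\gamma'$ with framings $(0,\varepsilon)$. Let $H$ be a regular neighborhood of $\gamma\cup b\cup F$. Up to diffeomorphism, the handlebody $H$ with its two framed curves $\gamma,\gamma'$ depends only on $\varepsilon$. Let $N$ and $N'$ be the results of surgery on $H$ along $\gamma$ and $\gamma'$. Then $M_{J_k}$ is obtained from $M^0$ by replacing $N$ with $N'$.

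The odd spin structures on $M^0$ and $M_{J_k}$ have characteristic sublinks $U\cup\gamma$ and $U\cup\gamma'$. They agree outside $N$ and $N'$, because $\gamma$ and $\gamma'$ are homologous in $H$. Hence they define a spin structure on the closed manifold $N'\cup-N$. This manifold does not depend on $k$, and each of its finitely many spin structures bounds. Attach a fixed spin filling to $M^0\times I$ along $N\times\{1\}$. We get a spin cobordism from $M^0$ to $M_{J_k}$ of bounded size, which we glue to $W^0$.
\end{proof}

This already shows that $\calt_\omega\neq0$. If $J_k$ is slice, both spin structures extend over the exterior of a slice disk. For even $k$, Proposition~\ref{prop:furuta} then gives $4k-1\leq18(c_0+2)$.

Let $\calj$ consist of the knots $J_k$ with $k$ even, together with their mirror images and reverses, each equipped with the filling above. Write $m(J)$ for the value of $m$ on this filling. It changes sign under mirroring, is unchanged by reversal, and is unbounded on $\calj$.

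\begin{lem}\label{lem:infection}
There is a constant $c_1$ with the following property. Let $Y'$ be obtained from a closed spin $3$-manifold $Y$ by infection along $r$ framed curves $\eta_i$ by knots $J^i\in\calj$, and give $Y'$ the induced spin structure. Then there is a marked cobordism from $Y$ to $Y'$ of size at most $c_1(|Y|+r)$ with $m=\sum_{\eta_i\ \mathrm{odd}}m(J^i)$.
\end{lem}

\begin{proof}
Glue each $M_{J^i}\times I$ to $Y\times I$ by identifying the surgery solid torus with a neighborhood of $\eta_i$. The result has size at most $|Y|+6r$, and its boundary is $Y'\sqcup-Y\sqcup\bigsqcup-M_{J^i}$. The spin structure of $Y$ extends over it, and the extension is odd on $M_{J^i}$ exactly when $\eta_i$ is odd. Cap off $M_{J^i}$ with the chosen filling in the odd case and with the trace in the even case.
\end{proof}

\section{Proof of Theorem~\ref{thm:omega}}\label{sec:omega}

\subsection{Knots with Alexander polynomial one}
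We choose $J^1,J^2,\dots\in\calj$ inductively, and let $K^i$ be the $(2^i,1)$-cable of $J^i$. It has Alexander polynomial one and lies in $\calt_\omega$ by \eqref{eq:infect}. All of its cyclic branched covers are homology spheres.

The knot $K^i$ is an unknot $U$ infected along a curve $\eta$, where $U\cup\eta$ is the $(2,2^{i+1})$ torus link. For $1\leq j\leq i$, the preimage of $\eta$ in $\Sigma_{2^j}(U)=S^3$ consists of $2^j$ curves with pairwise linking numbers $\pm2^{i-j}$. So the $0$-framing lifts to the framing $\mp(2^j-1)2^{i-j}$, which is odd exactly when $i=j$. By Lemma~\ref{lem:infection}, $\Sigma_{2^j}(K^i)$ bounds a marked manifold of size at most $c_22^j$, for a constant $c_2$. This manifold has $m=0$ if $i>j$, and $m=2^jm(J^j)$ if $i=j$.

For $i<j$, let $e_{ij}$ be the size of some spin filling of $\Sigma_{2^j}(K^i)$. Choose $J^j$ so that
\[ |m(J^j)|>18\Bigl(2(c_2+2)+\sum_{i<j}(e_{ij}+2)\Bigr). \]

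Suppose that a nontrivial combination $\#_i\,a_iK^i$ is slice. Choose $j$ to maximize $2^j|a_j|$. The $2^j$-fold branched cover of the slice disk is a $\Z_2$-homology ball. Adding $3$-handles gives a spin manifold of size at most $2\sum|a_i|$ whose boundary consists of $|a_i|$ copies of $\pm\Sigma_{2^j}(K^i)$ for each $i$. Cap these off with the fillings above. Proposition~\ref{prop:furuta} gives
\[ 2^j|a_j|\,|m(J^j)|\leq18\Bigl(\sum_{i\geq j}|a_i|(c_22^j+2)+\sum_{i<j}|a_i|(e_{ij}+2)\Bigr). \]
But $\sum_{i\geq j}|a_i|\leq2|a_j|$, and $|a_i|\leq2^j|a_j|$ for all $i$. This contradicts the choice of $J^j$. Hence $\Z^\infty\subset\Delta\cap\calt_\omega$.

\subsection{Spin structures on cyclic covers}
For a knot $E$, let $H(E)=\operatorname{Hom}(A(E),\F_2)$. This is the first cohomology of the infinite cyclic cover of $M_E$ with $\F_2$ coefficients, and it is finite. Choose $N_0\geq1$ with $t^{N_0}=1$ on $H(E)$. For $\chi\in H(E)$ and $x\in A(E)$, let $\delta(\chi,x)$ be the proportion of $j\in\Z/N_0$ for which $\chi(t^jx)=1$.

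\begin{prop}\label{prop:covers}
Let $\eta_1,\dots,\eta_r$ be an unlink of null-homologous curves in $S^3-E$. There is a constant $C$, depending only on $E$ and these curves, with the following property. Let $K$ be obtained from $E$ by infection along the $\eta_i$ by knots $J^i\in\calj$, and put
\[ \Phi(\chi)=\sum_i m(J^i)\,\delta(\chi,\eta_i). \]
Suppose that $aK\cs T$ is slice, where $a\geq1$ and the Alexander polynomials of $T$ and $E$ are coprime mod $2$. Then there is a subspace $P\subset H(E)^a$ of half the dimension such that $\bigl|\sum_l\Phi(\chi_l)\bigr|\leq aC$ for all $(\chi_1,\dots,\chi_a)\in P$.
\end{prop}

\begin{proof}
Connected sum is infection along a meridian. So the cobordism in the proof of Lemma~\ref{lem:infection}, before capping, joins $M_{aK\cs T}$ to $aM_K\sqcup M_T$. Glue it to the exterior of a slice disk to get $X$ with $\del X=aM_K\sqcup M_T$. The manifold $X$ has a spin structure $\sss_0$ that is even on each boundary component. Its infinite cyclic cover $\widetilde X$ has finite-dimensional homology over $\Q$ and over $\F_2$. By the Wang sequence, the $N$-fold cyclic covers $X_N$ have size bounded independently of $N$. The same is true of the cyclic covers $M_{E,N}$ of $M_E$.

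By Milnor duality \cite{Mil}, the image of $H^1(\widetilde X;\F_2)$ in $H(E)^a\oplus H(T)$ is a $t$-invariant Lagrangian for the cup product. By coprimality it is the sum of its intersections with $H(E)^a$ and $H(T)$. Both intersections are isotropic, so the first has half the dimension of $H(E)^a$. Call it $P$.

Let $\psi\in H^1(\widetilde X;\F_2)$ restrict to $(\chi_1,\dots,\chi_a,0)$. Let $N$ be any multiple of $N_0$ with $t^N\psi=\psi$. Then $\psi$ descends to a unique class on $X_N$ that vanishes on the preimage of a meridian. We let the $\chi_l$ descend in the same way. The class $\psi$ is zero on the cover of $M_T$. So we can glue $(X_N,\sss_0+\psi)$ to $-(X_N,\sss_0)$ along that cover. The remaining boundary is
\[ \bigsqcup_l\ (M_{K,N},\sss_0+\chi_l)\sqcup-(M_{K,N},\sss_0). \]

The manifold $M_{K,N}$ is obtained from $M_{E,N}$ by infection along the $rN$ curves $t^j\eta_i$. All of these are even for $\sss_0$. The curve $t^j\eta_i$ is odd for $\sss_0+\chi$ exactly when $\chi(t^j\eta_i)=1$. Attach the cobordisms of Lemma~\ref{lem:infection} to replace every $M_{K,N}$ by $M_{E,N}$. They contribute $\pm N\sum_l\Phi(\chi_l)$ to $m$.

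It remains to close up. We have $\Omega_3^{\mathrm{spin}}(S^1)\cong\Z_2$. So for each of the finitely many $\chi\in H(E)$, two copies of $(M_{E,N_0},\sss_0+\chi)$ bound a spin manifold over $S^1$. Its $(N/N_0)$-fold cyclic cover has boundary two copies of $(M_{E,N},\sss_0+\chi)$, and its size is at most $N/N_0$ times a fixed number of cells. Take two copies of the manifold built so far, and cap off with these covers. Proposition~\ref{prop:furuta} gives
\[ 2N\Bigl|\sum_l\Phi(\chi_l)\Bigr|\leq 2aCN+C', \]
where $C$ depends only on $E$ and the $\eta_i$, and $C'$ does not depend on $N$. Let $N\to\infty$.
\end{proof}

\subsection{Symmetric infection}\label{sec:symmetric}
A knot $E=X\cs-X$ can be placed so that it is invariant under the involution $\iota(v)=-v$ of $\mathbb R^3\cup\{\infty\}$ and passes through both fixed points. The map $\iota$ reverses the orientations of $S^3$ and of $E$. It acts freely on the exterior and rotates a meridian halfway around itself. It therefore lifts to a map $h$ of the infinite cyclic cover with
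\[ ht=th,\qquad h^2=t. \]

Suppose that curves $\eta_i$ and their images $\iota\eta_i$ together form an unlink. Infect along $\eta_i$ by a knot $J^i$, and along $\iota\eta_i$ by the mirror image of $J^i$, oriented so that $\iota$ extends. We call this \emph{symmetric infection}. The resulting knot $K$ is isotopic to $-K$, so $2K$ is slice.

Any finite list of elements of $A(E)$ is represented by such curves $\eta_i$. Indeed, every element of the knot group is a product of conjugates of meridians and their inverses. It is thus represented by the boundary of a thin disk, made of small meridional disks joined along a tree. By general position these disks and their images under $\iota$ are disjoint.

\subsection{Independence modulo $\Delta$}
For an odd prime $p$, let $X_p$ be the $(4,1)$-cable of the torus knot $T_{2,p}$, and let $E_p=X_p\cs-X_p$. Put $f_p=(t^p-1)/(t-1)\in\F_2[t]$. These polynomials are square-free and pairwise coprime. Since $f_p(t^4)=f_p^4$,
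\[ H(E_p)\cong\bigl(\F_2[t^{\pm1}]/(f_p^4)\bigr)^2 . \]
Choose curves $\eta_1,\dots,\eta_r$ as in Section~\ref{sec:symmetric} that represent all the elements $x_1,\dots,x_r$ of $A(E_p)\otimes\F_2$. Any infection of the slice knot $E_p$ by knots in $\calj$ lies in $\calt_\omega$, by \eqref{eq:infect}.

\emph{Elements of infinite order.} Infect along every $\eta_i$ by a single knot $J\in\calj$ with $m(J)>4N_0C$, where $C$ is given by Proposition~\ref{prop:covers}. Call the result $K_p'$. Then $\Phi(0)=0$, and $\Phi(\chi)\geq m(J)/N_0>4C$ for $\chi\neq0$.

A subspace $P\subset H(E_p)^a$ of half the dimension has nonzero projection to at least $a/2$ of the factors. Each of these projections is nonzero on at least half of $P$. So some element of $P$ has at least $a/4$ nonzero coordinates, and for it $\sum\Phi(\chi_l)>aC$. Hence $aK'_p\cs T$ is not slice for any $a\geq1$ and any $T$ whose polynomial is coprime to $f_p$ mod $2$. Taking inverses gives the same for $a\leq-1$.

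\emph{Elements of order two.} Now let $C$ be the constant for the link of all the $\eta_i$ and $\iota\eta_i$. Choose $J^i\in\calj$ with $m(J^i)>N_0\bigl(C+\sum_{l<i}m(J^l)\bigr)$. Let $K_p''$ be the symmetric infection of $E_p$ by these knots. Then
\[ \Phi(\chi)=\sum_i m(J^i)\bigl(\delta(\chi,x_i)-\delta(\chi\circ h,x_i)\bigr). \]
Each difference is a multiple of $1/N_0$ of absolute value at most one. So $|\Phi(\chi)|>C$ unless all the differences vanish.

Suppose that they all vanish. The function $x\mapsto1-2\delta(\chi,x)$ is the average of the characters $(-1)^{\chi\circ t^j}$ of $A(E_p)\otimes\F_2$. Distinct characters are linearly independent, so $\chi\circ h=\chi\circ t^j$ for some $j$. Since $h^2=t$, it follows that $\chi$ is killed by $t^{2j-1}-1$, which is square-free mod $2$. Thus $\chi$ is killed by $f_p$.

The kernel of $f_p$ has only a quarter of the dimension of $H(E_p)$. Every subspace of half the dimension therefore contains some $\chi$ with $|\Phi(\chi)|>C$. By Proposition~\ref{prop:covers}, $K_p''\cs T$ is not slice for any $T$ whose polynomial is coprime to $f_p$ mod $2$.

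Finally, suppose that a nontrivial combination of the $K_p'$, or a nonempty sum of distinct $K_p''$, lies in $\Delta$. Single out one prime $p$ that occurs. Let $T$ be the sum of the other terms and the appropriate knot with Alexander polynomial one. This contradicts what we have just shown. So $\calt_\omega/(\Delta\cap\calt_\omega)$ contains both $\Z^\infty$ and $\Z_2^\infty$, and hence their direct sum. \qed

\section{$K_i$ lies in $\calt_n$}\label{sec:Ki}

Fix $n\geq1$. Let $R=9_{46}$, and let $\alpha,\beta$ be the linking circles of the two bands of its standard Seifert surface; these are $\alpha_J,\alpha_D$ in \cite[Section 2]{CK}. They generate the two summands of
\[ A(R)=\Lambda/(t-2)\oplus\Lambda/(2t-1). \]
Cutting the band linked by $\alpha$ gives a ribbon disk, the \emph{$\alpha$-disk}. Parallel copies of $\alpha$ bound disjoint disks in its exterior, and that exterior has Alexander module $A(R)/\langle\alpha\rangle$. The $\beta$-disk is defined in the same way. The knots $R(\alpha,J)$ and $R(\beta,J)$ are slice for all $J$. Let $D$ be the positive untwisted Whitehead double of the right-handed trefoil, and put $Q=R(\beta,D)$.

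Let $E=(R\cs R)\cs-(R\cs R)$, with curves $\alpha_1,\dots,\alpha_4$ and $\beta_1,\dots,\beta_4$, where $\alpha_{j+2}=\iota\alpha_j$ and $\beta_{j+2}=\iota\beta_j$. The $\alpha_j$ form a basis of the $2$-eigenspace of $t$ on $A(E)\otimes\Q$, and $h$ preserves this eigenspace. Choose ten curves $\eta_1,\dots,\eta_{10}$ representing the classes $\alpha_j$ and $\alpha_j+\alpha_{j'}$ for $j<j'$. Take each to be a parallel copy of some $\alpha_j$, or a band sum of two such copies. Using distinct copies and generic thin bands, we may assume that the $\eta_l$, $\iota\eta_l$ and $\beta_j$ bound disjoint disks in $S^3$.

Given knots $I_1,I_2,\dots\in\calb_{n-1}$, let $K_i$ be the symmetric infection of $E$ along $\beta_1,\beta_2$ by $D$ and along each $\eta_l$ by $I_{10(i-1)+l}$.

\begin{prop}\label{prop:Ki}
The knot $K_i$ is negative amphichiral and lies in $\calt_n$.
\end{prop}

\begin{proof}
Amphichirality holds by construction. Infecting along the $\beta_j$ alone gives the slice knot $E'=(Q\cs Q)\cs-(Q\cs Q)$. So $K_i\in\calb_n$ by \eqref{eq:infect}.

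As $D$ is topologically slice, we may omit the infections along the $\beta_j$ when proving that $K_i$ is topologically slice. The curves $\eta_l$ and $\iota\eta_l$ bound disjoint disks in the exterior of the boundary sum of the four $\alpha$-disks. Remove a neighborhood $D^2\times D^2$ of each of these disks. Glue in a $4$-ball along $D^2\times S^1$, identified with a neighborhood of the infecting knot. This realizes the infections on the boundary. The result is a contractible manifold with boundary $S^3$ in which the knot is slice, and it is homeomorphic to $B^4$ by \cite{FQ}.
\end{proof}

We now specify the $I_\nu$.

\emph{The case $n=1$.} Let $I_\nu$ be the twist knot with Alexander polynomial $\Delta_\nu(t)=1+m_\nu(2-t-t^{-1})$, where $m_\nu\geq1$. It can be unknotted by changing the clasp, or by changing $m_\nu$ crossings of the opposite sign. So it lies in $\calb_0$ \cite[Proposition 3.1]{CHH}. If $\zeta$ is a primitive seventh root of unity, then
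\[ \Delta_\nu(\zeta)\Delta_\nu(\zeta^2)\Delta_\nu(\zeta^4)=g(m_\nu),\qquad g(m)=1+7m+14m^2+7m^3. \]
Choose distinct primes $\ell_\nu\equiv6\pmod{49}$ and the integers $m_\nu$ inductively, so that
\begin{itemize}
\item $\ell_\nu\nmid g(m_{\nu'})$ and $\ell_{\nu'}\mid m_\nu$ for all $\nu'<\nu$, and
\item $\ell_\nu$ divides $g(m_\nu)$ exactly once.
\end{itemize}
This is possible because $\ell_\nu$ splits completely in $\Q(\zeta+\zeta^{-1})$, so that $g$ has a simple root mod $\ell_\nu$.

\emph{The case $n\geq2$.} By Cheeger and Gromov \cite{ChG}, the von Neumann $\rho$-invariants of a fixed closed $3$-manifold are bounded. Choose $C_0>0$ greater than the bound for $M_{E'}$ plus $20(n-1)$ times the bound for $M_R$. Choose integers $u_1,u_2,\dots$ with
\[ u_j>3C_0\,j+\sum_{j'<j}u_{j'}. \]
Infect $R$ along $\alpha$ by the sum of $u_{2\nu-1}$ right-handed trefoils, and along $\beta$ by the sum of $u_{2\nu}$ left-handed trefoils. Either infection alone gives a slice knot, so the result lies in $\calb_1$ by \eqref{eq:infect}. Let $\xi$ be an unknotted curve representing $\alpha+\beta$, which generates $A(R)\otimes\Q$. Apply the operator $R(\xi,\cdot)$ a total of $n-2$ times to obtain $I_\nu\in\calb_{n-1}$.

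\section{Proof of Theorem~\ref{thm:finite}}\label{sec:finite}

Suppose that
\[ K=K_{i_1}\cs\cdots\cs K_{i_s}\cs T \]
is $(n+1)$-negative, where $s\geq1$, the indices are distinct, and $T\in\calt_n$ has Alexander polynomial one. We will derive a contradiction. Let $V$ be an $(n+1)$-negaton for $K$ with basis surfaces $S_1,\dots,S_r$. Let $W$ be the exterior of the slice disk, so that $\del W=M_K$, $H_1(W)=\Z$, and $W$ has Euler characteristic $r$. The copies of $\alpha$ span a subspace of $A(K)\otimes\Q$ of dimension $4s$. Let $\lambda$ be the map from this subspace to $H_1(W;\Q[t^{\pm1}])$.

\subsection{The case $\operatorname{rank}\lambda<2s$}
We use the Ozsv\'ath--Szab\'o correction terms \cite{OS} of $\Sigma_q(K)$, for a large prime $q$. Let $\sss_0$ be the unique spin structure, and let $\widehat z$ be the Poincar\'e dual of $z$. We need three facts.
\begin{enumerate}
\item If $z\in H_1(\Sigma_q(K))$ dies in the $q$-fold branched cover of $V$, then $d(\Sigma_q(K),\sss_0+\widehat z)\geq0$. This is \cite[Theorem 6.5]{CHH}, where the metabolizer is the group of such $z$.
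\item Infecting a rational homology sphere by a $0$-positive knot does not increase any $d$-invariant, and infecting it by a $0$-negative knot does not decrease any. Indeed, in $Y\times I$ we may replace the infection solid torus times $I$ by the exterior of a concordance to the unknot in a definite manifold. The result is a definite cobordism with the homology of $Y\times I$ plus a diagonal unimodular summand, and the inequality of \cite[Theorem 9.6]{OS} applies.
\item For every sufficiently large prime $q$ there is an integer $k$ such that $d(\Sigma_q(Q),\sss_0+k\widehat\alpha)<0$ \cite[Sections 5 and 6]{CK}. Here $\alpha$ also denotes a lift, which has order $2^q-1$.
\end{enumerate}
Since $D$ is $0$-positive and $\alpha$ dies in the cover of the $\alpha$-disk, (2) gives
\[ d(\Sigma_q(Q),\sss_0+j\widehat\alpha)\leq d(\Sigma_q(R),\sss_0+j\widehat\alpha)=0\quad\text{for all }j. \]
Also $d(\Sigma_q(Q),\sss_0)=0$ because $Q$ is slice, and $d(\Sigma_q(T))=0$ by \cite[Proposition 1.2]{CHH}. By (2), the infections by the $0$-bipolar knots $I_\nu$ do not affect the $d$-invariants. We may therefore compute them on
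\[ 2s\,\Sigma_q(Q)\cs-2s\,\Sigma_q(Q)\cs\Sigma_q(T). \]

The kernel of $\lambda$ has dimension greater than $2s$. So it meets the span of the $2s$ copies of $\alpha$ in the summands $Q$. After multiplying by an integer, we get a nonzero integral combination $z=\sum z_l\alpha_l$ of these copies that dies in $H_1(W;\Lambda)$. Its image dies in every branched cover of $V$. Say $z_1\neq0$, and take $q>|z_1|$. Every prime factor of $2^q-1$ exceeds $q$, so $jz_1\equiv k\pmod{2^q-1}$ for some $j$. Then
\[ d(\Sigma_q(K),\sss_0+j\widehat z)=\sum_l d(\Sigma_q(Q),\sss_0+jz_l\widehat\alpha)<0, \]
which contradicts (1).

\subsection{Separating a curve from its mirror}
From now on $\operatorname{rank}\lambda\geq2s$. Each summand $K_i$ contributes four dimensions to the domain of $\lambda$. If $\lambda$ has rank at least two on exactly $s'$ of these subspaces, then $2s\leq s+3s'$. So we can fix a summand $K_i$ with $i\geq s/3$ on which $\lambda$ has rank at least two.

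We claim that $\lambda(\eta)$ and $\lambda(h\eta)$ are linearly independent for one of the ten curves $\eta$ in this summand. If not, the quadratic map $v\mapsto\lambda(v)\wedge\lambda(hv)$ on $\Q^4$ vanishes on all $\alpha_j$ and $\alpha_j+\alpha_{j'}$, and hence identically. As $\lambda$ has rank at least two, it follows that $\lambda h=e\lambda$ for some $e\in\Q$. But $h^2=t=2$ on this subspace, so $e^2=2$, which is impossible.

Fix such a curve $\eta$, and let $I_\nu$ be its infecting knot. Take the $(t-2)$-primary summand of the torsion module $H_1(W;\Q[t^{\pm1}])$ and divide it by the line spanned by $\lambda(h\eta)$. Let $B$ be the image of $H_1(W;\Lambda)$ in this quotient. Then $B$ is torsion-free and finitely generated over $\Lambda$, and $t-2$ is nilpotent on it. So $B$ is a free $\Z[1/2]$-module of finite rank. In $B$ we have
\begin{equation}\label{eq:split}
\eta\neq0,\qquad \iota\eta=0,\qquad\text{and every copy of $\beta$ is zero.}
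\end{equation}

\subsection{The case $\operatorname{rank}\lambda\geq2s$ and $n=1$}
We use twisted Reidemeister torsion, as in \cite{KL}. Let $e$ be minimal with $\eta\notin7^eB$. Choose a character $\chi\colon B\to\Z/7^e$ such that $\chi(\eta)$ has order $7$. On $B/7^eB$ the element $t^3-1$ is nilpotent. So $t^N$ acts trivially there for some $N=3\cdot7^a$.

Thus $\chi$ defines a character on the $N$-fold cyclic cover $W_N$, which we take to vanish on the preimage of a meridian. Let $\mathbf F$ be the $7^e$th cyclotomic field. Together with $H_1(W_N)\to\Z$, the character $\chi$ gives a local system with values in $\mathbf F(t)$. Write $\doteq$ for equality up to roots of unity and powers of $t$, and call an element $u\bar u$ a \emph{norm}.

The infinite cyclic covers of $W$ and $M_K$ have finite $H_1$ with $\F_7$ coefficients, and this property passes to $7$-power cyclic covers \cite[Lemma 4]{CG}. It follows that the twisted $H_0$ and $H_1$ of $W_N$ and $M_{K,N}$ vanish. By duality $M_{K,N}$ is acyclic, and $W_N$ has twisted homology only in degree two, of dimension $rN$. The groups $\pi_1(S_j)$ lie in the second derived subgroup, so the $rN$ lifts of the $S_j$ define twisted classes. Their intersection matrix is $-I$, so they form a basis. Use this basis and its dual to define the torsions of $W_N$ and $(W_N,M_{K,N})$. Multiplicativity and duality for torsion then give
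\[ \tau(M_{K,N})\doteq\tau(W_N)\overline{\tau(W_N)} . \]

Let $K^0$ be the sum of $s$ copies of $E$, so that $A(K^0)=A(K)$. By \eqref{eq:split}, $\chi$ extends over the exterior of the sum of the $\beta$-disks for $K^0$. The same argument shows that $\tau(M_{K^0,N})$ is a norm.

Infection along a lifted curve $x$ multiplies the torsion by the Alexander polynomial of the infecting knot, evaluated at the root of unity $\chi(x)$. The knots $D$ and $T$ contribute nothing. We conclude that
\begin{equation}\label{eq:norm}
\prod_{\eta'}\ \prod_{j=0}^{N-1}\Delta_{\nu(\eta')}\bigl(\chi(t^j\eta')\bigr)\doteq u\bar u
\end{equation}
for some $u\in\mathbf F(t)$. Here $\eta'$ runs over all the curves infected by some $I_{\nu(\eta')}$ or its mirror.

Let $v$ be the valuation at a prime of $\mathbf F$ above $\ell=\ell_\nu$, extended to $\mathbf F(t)$ by Gauss's lemma. The prime $\ell$ is unramified. It has even order in the cyclic group $(\Z/7^e)^\times$, so complex conjugation preserves $v$. Hence $v(u\bar u)$ is even.

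On the left of \eqref{eq:norm}, the curve $\iota\eta$ contributes $1$. The curve $\eta$ contributes $g(m_\nu)^{N/3}$, which has odd valuation $N/3$. Every other factor has the form $\Delta_{\nu'}(\zeta)$, with $\nu'\neq\nu$ and $\zeta$ of $7$-power order. We check that it has valuation zero. For $\nu'>\nu$ this holds because $\ell\mid m_{\nu'}$. Suppose that $\nu'<\nu$ and that $\Delta_{\nu'}(\zeta)$ vanishes in the residue field. Then $\zeta\neq1$, and $\zeta$ reduces into $\F_{\ell^2}$. Since $49\nmid\ell^2-1$, it has order $7$. Then $\ell\mid g(m_{\nu'})$, which was excluded. So the left side of \eqref{eq:norm} has odd valuation, a contradiction.

\subsection{The case $\operatorname{rank}\lambda\geq2s$ and $n\geq2$}\label{sec:rho}
We adapt the argument of \cite{CHL}. Undo the connected sums, and all the infections except those by $D$, using the uncapped cobordisms from the proof of Lemma~\ref{lem:infection}. Let $Z$ be the union of $W$ and these cobordisms. Its boundary consists of $s$ copies of $M_{E'}$, one copy of $M_T$, $20(n-1)s$ copies of $\pm M_R$, and the zero surgeries on the sums of trefoils. The Mayer--Vietoris sequence gives $H_1(Z)=\Z$ and $H_1(Z;\Lambda)=H_1(W;\Lambda)$.

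Let $\pi=\pi_1(Z)$. Define normal subgroups
\[ \pi^{[1]}=[\pi,\pi],\quad \pi^{[2]}=\ker(\pi^{[1]}\to B),\quad \pi^{[j+1]}=\ker\bigl(\pi^{[j]}\to H_1(\pi^{[j]};\Q)\bigr)\ \ (j\geq2). \]
Each $\Gamma_j=\pi/\pi^{[j]}$ is poly-(torsion-free abelian), with $\Gamma_j^{(j)}=1$.

Consider a curve $\eta'$ infected by some $I_{\nu'}$ or its mirror. That knot is built from $n-1$ nested copies of $\pm R$. Let $\mu_1=\eta',\mu_2,\dots,\mu_{n-1}$ be their meridians, starting from the outside. In $Z$, the curve $\mu_{j+1}$ is identified with $\xi$ in the $j$th copy. The curves $\alpha$ and $\beta$ in the last copy are identified with the meridians $\mu_n^+$ and $\mu_n^-$ of the two sums of trefoils. The group of each copy is normally generated by its meridian. So $\mu_j$ and $\mu_n^\pm$ lie in $\pi^{[j]}$ and $\pi^{[n]}$ respectively. For the same reason, if $\eta'=0$ in $B$, then both $\mu_n^\pm$ lie in $\pi^{[n+1]}$.

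Suppose instead that $\eta'\neq0$ in $B$, that is, $\mu_1\notin\pi^{[2]}$. If $\mu_j\notin\pi^{[j+1]}$, then the group of the $j$th copy has infinite cyclic image in $\Gamma_{j+1}$. By Lemma~\ref{lem:higher}(2), the kernel of
\[ A(R)\otimes\Q\to H_1(Z;\Q\Gamma_{j+1})=H_1(\pi^{[j+1]};\Q) \]
is a proper submodule. It therefore contains neither $\xi$ nor both of $\alpha$ and $\beta$. By induction, at least one of $\mu_n^\pm$ is not in $\pi^{[n+1]}$.

Now take $\Gamma=\Gamma_{n+1}$. By Lemma~\ref{lem:higher}(1), the $\rho$-invariants of the components of $\del Z$ sum to zero. The copies of $M_{E'}$ and $\pm M_R$ contribute at most $C_0s$ in absolute value. When the coefficient system on a zero surgery has abelian image, the $\rho$-invariant is the normalized integral of the Levine--Tristram signature if the meridian survives, and is zero otherwise \cite{COT,CHL}. This applies to $M_T$, whose commutator subgroup is perfect, and gives zero. It also applies to the sums of trefoils, which map into $\pi^{[n]}/\pi^{[n+1]}$.

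Each sum of $u_j$ trefoils that occurs is paired with its mirror. So these components contribute $\frac43\sum_j\epsilon_ju_j$ in total, with $\epsilon_j\in\{-1,0,1\}$. By \eqref{eq:split} and the previous two paragraphs on $\mu_n^\pm$, one of $\epsilon_{2\nu-1}$ and $\epsilon_{2\nu}$ is nonzero. The largest $j$ with $\epsilon_j\neq0$ therefore satisfies $j\geq i\geq s/3$. By the choice of the $u_j$,
\[ \tfrac43\Bigl|\sum_j\epsilon_ju_j\Bigr|>4C_0\,j>C_0s. \]
This is a contradiction.

Thus no nonempty sum of distinct $K_i$ lies in $\langle\calt_{n+1},\Delta\cap\calt_n\rangle$. Together with Proposition~\ref{prop:Ki}, this proves Theorem~\ref{thm:finite}. \qed

\section{Appendix on higher-order linking forms}\label{sec:appendix}

The following lemma is a version for negatons of results in \cite[Sections 5 and 6]{CHL}. We keep the notation of Section~\ref{sec:rho}.

\begin{lem}\label{lem:higher}
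Let $\Gamma=\Gamma_j$, where $1\leq j\leq n+1$.
\begin{enumerate}
\item The $\rho$-invariants over $\Gamma$ of the components of $\del Z$ sum to zero.
\item Suppose that a component $M=\pm M_R$ of $\del Z$ has infinite cyclic image in $\Gamma$. Then the Blanchfield form vanishes on the kernel of $A(R)\otimes\Q\to H_1(Z;\Q\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\calk$ be the skew field of fractions of $\Q\Gamma$. A connected finite complex with $b_1=1$ and a nontrivial map to $\Gamma$ has $H_0=H_1=0$ over $\calk$ \cite[Propositions 2.9 and 2.11]{COT}. Hence a zero surgery with a nontrivial coefficient system is $\calk$-acyclic, and $H_2(W;\calk)$ has dimension $r$. The $S_l$ lift to the $\Gamma$-cover and have intersection matrix $-I$, so they form a basis of $H_2(W;\calk)$.

Up to homotopy, the closure $Z'$ of $Z-W$ is obtained from $\del Z$ by attaching one annulus for each infection. The annulus joins the infection curve to the meridian of the infecting knot. So $H_2(Z',\del Z;\calk)$ has one generator for each annulus whose core is trivial in $\Gamma$. The boundary of such a generator is the meridian of a component with trivial coefficients, since the infection curve is null-homologous. These meridians are independent in $H_1(\del Z;\calk)$. Thus $H_2(\del Z;\calk)\to H_2(Z';\calk)$ is onto, and $H_2(Z;\calk)$ is generated by the $S_l$ and classes from $\del Z$.

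The same holds over $\Q$, where the annuli for the connected sums join the meridians along a tree and so add no classes. Hence the $L^2$-signature and the ordinary signature of $Z$ both equal $-r$. Their difference is $\rho(\del Z)$, which proves (1).

For (2), let $x,x'$ be $\Q\Gamma$-cycles in $M$ that bound $\Q\Gamma$-chains $y,y'$ in $Z$. Let $y_0$ be a $\calk$-chain in $M$ with boundary $x$. Up to sign, the linking of $x$ and $x'$ in $\calk/\Q\Gamma$ is $(y-y_0)\cdot y'$. Write $[y-y_0]=\sum k_lS_l+y_1$, where $y_1$ comes from $\del Z-M$. Pairing with $S_l$ shows that $k_l\in\Q\Gamma$, and $y_1\cdot y'=0$. So the linking is zero.

On classes from $A(R)\otimes\Q$, this linking is the image of the classical Blanchfield form under the map $\Q(t)/\Q[t^{\pm1}]\to\calk/\Q\Gamma$ that sends $t$ to the meridian. This map is injective because $\Q\Gamma$ is free over $\Q[t^{\pm1}]$. This proves (2).
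\end{proof}

\end{document}
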